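\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Area}{Area}
\newcommand{\T}{\mathcal{T}}
\newcommand{\oT}{\overline{\mathcal{T}}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Spec}{\mathcal{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Billiard paths and the Weil--Petersson length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the limits of closed Weil--Petersson geodesics of bounded length are exactly the closed billiard paths that reflect in the boundary of moduli space. We prove a formula of Neumann--Zagier type: replacing a reflection by $n$ Dehn twists shortens the path by an explicit multiple of $|n|^{-1/2}$, to leading order. As applications we prove that the length spectrum is well ordered of type $\omega^\omega$, a statement announced by Brock and Bromberg, identify all of its derived sets, and find the rate at which its counting function blows up.
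\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected orientable surface of genus $g$ with $p$ punctures, of complexity $\xi=3g-3+p\ge1$. A pseudo-Anosov class $\Phi\in\Mod(S)$ translates a Weil--Petersson (WP) geodesic in the Teichm\"uller space $\T$ by a distance $\|\Phi\|$. The numbers $\|\Phi\|$ are the lengths of the closed geodesics of moduli space, and they form its \emph{length spectrum} $\Spec(S)$.

This spectrum is not discrete, because arbitrarily large Dehn twists can be performed at bounded cost. In this respect it resembles the set of volumes of hyperbolic $3$--manifolds. For volumes there is a complete picture. J\o rgensen and Thurston \cite{Th} showed that they form a well-ordered set of type $\omega^\omega$ with finite multiplicities, in which all accumulation comes from Dehn filling. Neumann and Zagier \cite{NZ} computed the rate of accumulation.

In this paper we establish the corresponding picture for $\Spec(S)$. Our main result (Theorem \ref{thm:fill}) is the analogue of the Dehn filling theorem together with the Neumann--Zagier formula. The role of cusped manifolds is played by billiard paths.

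\subsection*{Billiard paths and their fillings}
In the WP completion $\oT$, each curve $\alpha$ determines a \emph{wall} $W(\alpha)$, the locus where $\alpha$ is pinched. A \emph{closed billiard path} is a piecewise geodesic $B$ in $\oT$, with $B(t+L)=\psi B(t)$ for some $\psi\in\Mod(S)$, which lies in $\T$ except at its vertices and reflects there in the walls that it meets. See Definition \ref{def:billiard}.

Suppose that one period of $B$ has $k$ vertices, and that the multicurve $\sigma_i$ is pinched at the $i$th vertex. We call $L$ the \emph{length} of $B$ and $w=\sum_i|\sigma_i|$ its \emph{weight}. For $\alpha\in\sigma_i$ let $s_{i,\alpha}\in(0,1]$ be the sine of the angle at which $B$ meets $W(\alpha)$. Each integer vector $n=(n_{i,\alpha})\in\ZZ^w$ determines a \emph{filling} of $B$, the mapping class
\begin{equation}\label{eq:filling}
\Phi_n=T_1\cdots T_k\,\psi,\qquad T_i=\prod_{\alpha\in\sigma_i}T_\alpha^{\,n_{i,\alpha}},
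\end{equation}
where $T_\alpha$ is the Dehn twist about $\alpha$. Performing these twists at the vertices turns $B$ into a $\Phi_n$--invariant path $B_n$.

We use the normalization of the WP metric in \cite{W08}, and set
\[
\kappa=\frac{4\pi}{3\sqrt3}\Big(\frac{\Gamma(5/6)\,\Gamma(1/2)}{\Gamma(4/3)}\Big)^{3/2}\approx 8.11 .
\]

\begin{thm}\label{thm:fill}
Let $B$ be a closed billiard path of length $L$ and positive weight, and let $N=\min|n_{i,\alpha}|$. If $N$ is large enough then $\Phi_n$ is pseudo-Anosov, and its axis is at Hausdorff distance $O(N^{-1/6})$ from $B_n$. Moreover, as $N\to\infty$,
\[
\|\Phi_n\|=L-\kappa\sum_{i,\alpha}\frac{s_{i,\alpha}}{\sqrt{|n_{i,\alpha}|}}+o\big(N^{-1/2}\big).
\]
\end{thm}

There is no restriction on the signs or the relative sizes of the exponents, and the constant $\kappa$ does not depend on $S$. Every degeneration of closed geodesics of bounded length is of this form:

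\begin{thm}\label{thm:limit}
Let $\Phi_m$ be pairwise non-conjugate pseudo-Anosov classes with $\|\Phi_m\|$ bounded. After passing to a subsequence and conjugating, the $\Phi_m$ are fillings of a single closed billiard path of positive weight, with $N\to\infty$.
\end{thm}

\subsection*{The structure of the spectrum}
We count a closed geodesic as a billiard path of weight zero. Let $\Lambda_j$ be the set of lengths of closed billiard paths of weight at least $j$, and let $w(L)$ be the largest weight of a closed billiard path of length at most $L$.

\begin{thm}\label{thm:spectrum}
The length spectrum has the following properties.
\begin{enumerate}
\item $\Spec(S)$ is well ordered, and each length is attained by finitely many conjugacy classes.
\item The closure of $\Spec(S)$ is $\Lambda_0$, and for $j\ge1$ its $j$th derived set is $\Lambda_j$.
\item For $L\ge\min\Spec(S)$, the order type of $\Spec(S)\cap[0,L]$ is at least $\omega^{w(L)}$ and less than $\omega^{w(L)+1}$. As $L\to\infty$ the ratio $w(L)/L$ has a finite positive limit. In particular $\Spec(S)$ has order type $\omega^\omega$.
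\end{enumerate}
\end{thm}

Let $P(L)$ be the number of pseudo-Anosov conjugacy classes with $\|\Phi\|\le L$. It is finite exactly when $L<L_1:=\min\Lambda_1$, and we can say how it becomes infinite.

\begin{thm}\label{thm:count}
There is $C>0$ such that $P(L_1-\ep)\sim C\ep^{-2}$ as $\ep\to0^+$.
\end{thm}

The constant is computed in Section \ref{sec:spectrum} from the angles of the shortest billiard paths of positive weight.

For example, let $S$ be the once-punctured torus, and let $\delta\approx6.6$ be the distance between the walls of two curves that intersect once. Then $w(L)=\lfloor L/\delta\rfloor$, so the first accumulation point of order $j$ is $j\delta$, and
\[
\Big\|\begin{pmatrix}n&-1\\1&0\end{pmatrix}\Big\|=\delta-\frac{\kappa}{\sqrt{|n|}}+o\big(|n|^{-1/2}\big).
\]

\subsection*{Bottlenecks}
To prove Theorem \ref{thm:fill} we have to locate the axis of $\Phi_n$, in a region where the metric is incomplete and the curvature is bounded away from neither $0$ nor $-\infty$. We use the idea behind the bottleneck theorem of Minsky and Modami \cite{MM}, which develops arguments of \cite{BMM,Mod16}. The Gauss--Bonnet theorem bounds the total curvature of a ruled surface spanned between two paths. Wherever that surface is wide and the ambient curvature is definite, it uses up a definite part of the bound. So the two paths must come together.

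In \cite{MM} this is applied to infinite rays. We apply it to a periodic path with small corners, so that the bound is itself small (Proposition \ref{prop:bottleneck}). The resulting estimate does not depend on what the path does near the walls. This is what makes it uniform in $n$.

\subsection*{Historical remarks}
Wolpert \cite{W03} showed that geodesics of bounded length subconverge, up to Dehn twists, to piecewise geodesics with vertices on the strata. He observed the reflection property of such limits in \cite[\S4]{W08}. Theorem \ref{thm:limit} is a periodic form of these results. Yamada \cite{Y10} unfolded the reflections into a $\CAT(0)$ space, the Teichm\"uller--Coxeter complex.

Brock \cite{Br} proved that $\|\Phi\|$ is comparable to the volume of the mapping torus of $\Phi$. Brock and Bromberg \cite{BB} made one of these inequalities explicit. In the introduction to \cite{BB} they also announced that the length spectrum, enlarged by billiard paths in Yamada's complex, is well ordered of type $\omega^\omega$. The proof was deferred to a sequel, and we know of no published proof. Leininger, Minsky, Souto and Taylor \cite{LMST} gave upper bounds, independent of the exponent, for translation lengths of classes composed with powers of a Dehn twist.

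Thus the order type in Theorem \ref{thm:spectrum} is the one predicted in \cite{BB}, and well-ordering by itself follows quickly from Wolpert's theorem. To our knowledge Theorem \ref{thm:fill}, the description of the derived sets and of the growth of the order type, and Theorem \ref{thm:count} are new.

\subsection{Plan of the paper}
Section \ref{sec:background} collects the facts about the WP metric that we use, and computes distances in the model for a neighborhood of a wall. In Section \ref{sec:billiard} we define billiard paths and show that they minimize length among paths that meet the same walls. Section \ref{sec:bottleneck} contains the Gauss--Bonnet argument. Theorem \ref{thm:fill} is proved in Section \ref{sec:fill}, Theorem \ref{thm:limit} in Section \ref{sec:limit}, and Theorems \ref{thm:spectrum} and \ref{thm:count} in Section \ref{sec:spectrum}.

\section{Background}\label{sec:background}

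\subsection{Weil--Petersson geometry}\label{subsec:WP}
We refer to \cite{DW,W03,W08} for the following facts, and to \cite{BH} for $\CAT(0)$ geometry. Geodesics are parametrized by arclength unless we say otherwise.

The WP metric on $\T$ has negative sectional curvature, and $\Mod(S)$ acts on $\T$ properly discontinuously by isometries. The completion $\oT$ is a $\CAT(0)$ space. It is the union of the strata $\calS(\sigma)$, where $\calS(\sigma)$ consists of the surfaces on which exactly the multicurve $\sigma$ is pinched. A geodesic that contains a point of $\T$ has its whole interior in $\T$. The length function $\ell_\alpha$ of a curve is strictly convex along geodesics in $\T$.

The wall $W(\alpha)=\{\ell_\alpha=0\}$ is closed and convex, and $T_\alpha$ fixes it pointwise. Every point of $\oT$ has a neighborhood that meets only the walls through that point. Bridgeman and Bromberg \cite{BrB} proved that the walls of two intersecting curves are at distance at least $\delta$, the constant of the introduction. We write $\tw(\sigma)$ for the group generated by the Dehn twists about the curves of $\sigma$.

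Every mapping class either fixes a point of $\oT$ or translates a geodesic line in $\oT$, called an axis. A pseudo-Anosov class has a unique axis, and it lies in $\T$. Conversely, a class with an axis in $\T$ is pseudo-Anosov. Indeed it has infinite order, and a periodic curve would have a length function that is both periodic and strictly convex along the axis.

A path $c$ is \emph{$\Phi$--periodic} if $c(t+L)=\Phi c(t)$ for some $L>0$ and all $t$. The length of one period of such a path is at least $\|\Phi\|$.

\subsection{The metric near a stratum}
Let $H$ be the completion of the half-plane $\{\rho>0,\ \theta\in\RR\}$ with the metric
\[
d\rho^2+f(\rho)^2d\theta^2,\qquad f(\rho)=\frac{\rho^3}{4\pi^2}.
\]
It is a $\CAT(0)$ space, obtained by adding one point, at which $\rho=0$. The following expansion refines that of Masur \cite{Mas}; see also \cite{DW,Y04}.

\begin{thm}[{Wolpert \cite[Corollary 4]{W03}}]\label{thm:chart}
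Each $x\in\calS(\sigma)$ has a $\tw(\sigma)$--invariant neighborhood of the form $Z\times\prod_{\alpha\in\sigma}H_\alpha$. Here $Z$ is a ball about $x$ in $\calS(\sigma)$, and $H_\alpha$ is a ball about the added point of $H$, with coordinates $\rho_\alpha,\theta_\alpha$. The wall $W(\alpha)$ is $\{\rho_\alpha=0\}$, and $T_\alpha$ translates $\theta_\alpha$ by $\pm1$. The WP metric is $1+O(\sum_\alpha\rho_\alpha^3)$ times the product metric.
\end{thm}

Wolpert writes each factor as $\pi^3(4dr^2+r^6d\vartheta^2)$. Our coordinates are $\rho=2\pi^{3/2}r$ and $\theta=\vartheta/2\pi$. We call the neighborhood in Theorem \ref{thm:chart} the \emph{chart} at $x$.

\begin{thm}[{Wolpert \cite[\S4]{W08}}]\label{thm:cone}
The cone of initial vectors of constant speed geodesics issuing from $x\in\calS(\sigma)$ is isometric to $\RR_{\ge0}^\sigma\times T_x\calS(\sigma)$. The $\alpha$--coordinate of a geodesic is the initial derivative of $(2\pi\ell_\alpha)^{1/2}$, or equivalently of the distance to $W(\alpha)$. It vanishes if and only if the geodesic lies in $W(\alpha)$. The remaining coordinates are determined by the initial derivatives of the lengths of curves disjoint from $\sigma$.
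\end{thm}

In particular $\tw(\sigma)$ acts trivially on this cone. The constant $\kappa$ comes from the following computation.

\begin{lem}\label{lem:model}
The distance in $H$ between $(\rho,\theta)$ and $(\rho',\theta')$, with $m=|\theta-\theta'|$, is
\[
\rho+\rho'-(\kappa+o(1))\,m^{-1/2},
\]
where $o(1)\to0$ as $m^{1/2}\min(\rho,\rho')\to\infty$.
\end{lem}

\begin{proof}
The map $(\rho,\theta)\mapsto(a\rho,a^{-2}\theta)$ multiplies distances by $a$, so we may assume $m=1$. Put
\[
I(X)=\int_1^X\frac{dx}{x^3\sqrt{x^6-1}},\qquad I=I(\infty)=\frac{\Gamma(5/6)\,\Gamma(1/2)}{6\,\Gamma(4/3)}.
\]
Consider a geodesic on which $\rho$ has minimum $b$. Clairaut's relation is $f(\rho)^2|\dot\theta|=f(b)$. Hence, between the minimum and the point where $\rho=bX$, the coordinate $\theta$ changes by $4\pi^2b^{-2}I(X)$. The length of this arc is
\[
b\int_1^X\frac{x^3\,dx}{\sqrt{x^6-1}}=b\Big(\frac{\sqrt{X^6-1}}{X^2}-2I(X)\Big),
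\]
as one checks by differentiating in $X$.

For large $\rho$ and $\rho'$, continuity gives a value $b=(8\pi^2I)^{1/2}+o(1)$ for which $\theta$ changes by exactly $1$ between heights $\rho$ and $\rho'$ on opposite sides of the minimum. This arc is minimizing because $H$ is $\CAT(0)$. Its length is $\rho+\rho'-4Ib+o(1)$, and $4I(8\pi^2I)^{1/2}=\kappa$.
\end{proof}

\subsection{Limits of geodesic segments}
We use Wolpert's compactness theorem \cite{W03} in the form given by Modami \cite[Theorem 4.5]{Mod15}.

\begin{thm}\label{thm:GLT}
Let $\zeta_m:[0,D]\to\T$ be geodesics. After passing to a subsequence, there are times $0=t_0<\dots<t_{k+1}=D$, multicurves $\tau\subseteq\sigma_0,\dots,\sigma_{k+1}$, and a path $\zeta:[0,D]\to\oT$ with the following properties.
\begin{enumerate}
\item $\zeta(t_i)\in\calS(\sigma_i)$, and on each interval $(t_i,t_{i+1})$ the path $\zeta$ is a geodesic in $\calS(\tau)$.
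\item There are $g_m\in\Mod(S)$ and $U_{i,m}\in\tw(\sigma_i\smallsetminus\tau)$, for $1\le i\le k$, such that $U_{i,m}\cdots U_{1,m}\,g_m\,\zeta_m\to\zeta$ on $[t_i,t_{i+1}]$ for each $0\le i\le k$.
\end{enumerate}
\end{thm}

\section{Billiard paths}\label{sec:billiard}

\begin{definition}\label{def:billiard}
A \emph{closed polygon} of length $L$ and monodromy $\psi$ is a unit speed path $B:\RR\to\oT$ with $B(t+L)=\psi B(t)$, together with increasing times $t_i$, $i\in\ZZ$, satisfying $t_{i+k}=t_i+L$. We require that $B$ is a geodesic in $\T$ on each $(t_i,t_{i+1})$, and that $x_i=B(t_i)$ lies in a stratum $\calS(\sigma_i)$ with $\sigma_i\neq\emptyset$. We normalize so that $0<t_1<\dots<t_k<L$.

Let $u_i^\pm$ be the initial vectors of the geodesics $c_i^\pm(t)=B(t_i\pm t)$. The polygon is a \emph{closed billiard path} if for every $i$ the vectors $u_i^+$ and $u_i^-$ have opposite components in $T_{x_i}\calS(\sigma_i)$, and equal $\alpha$--coordinates for all $\alpha\in\sigma_i$. This common $\alpha$--coordinate is $s_{i,\alpha}$.
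\end{definition}

By Theorem \ref{thm:cone}, the $\alpha$--coordinates of $u_i^\pm$ are positive in any closed polygon.

Given a closed polygon and exponents $n$, define $T_1,\dots,T_k$ and $\Phi_n$ by \eqref{eq:filling}. Extend to all $i$ by $T_{i+k}=\psi T_i\psi^{-1}$. Define $G_i$ by $G_0=1$ and $G_i=G_{i-1}T_i$, and set
\[
B_n(t)=G_iB(t)\qquad\text{for }t\in[t_i,t_{i+1}].
\]
This path is continuous because $T_i$ fixes $x_i$. Since $G_{i+k}=\Phi_nG_i\psi^{-1}$, it is a closed polygon of length $L$ and monodromy $\Phi_n$. If $B$ is a billiard path then so is $B_n$, with the same numbers $s_{i,\alpha}$, because twists act trivially on tangent cones.

When we work near the $i$th vertex of $B_n$ we always translate by $G_{i-1}^{-1}$. The vertex is then $x_i$, and the two sides issuing from it are $c_i^-$ and $T_ic_i^+$.

\begin{lem}\label{lem:minimal}
Let $B$ be a closed billiard path of length $L$ and monodromy $\psi$.
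\begin{enumerate}
\item If $r$ is less than the lengths of the sides, then a path from $c_i^-(r)$ to $c_i^+(r)$ that meets $W(\alpha)$ for every $\alpha\in\sigma_i$ has length at least $2r$.
\item Suppose that a period of a $\psi$--periodic path meets all the walls of $\sigma_1$ in some order, then all the walls of $\sigma_2$, and so on up to $\sigma_k$. Then its length is at least $L$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (2). The proof of (1) is the same, with one vertex and with fixed endpoints.

Straighten the path between the chosen points on the walls. For a given $i$, let these points be $y_j\in W(\alpha_j)$, $j=1,\dots,q$, listed in order, where $\sigma_i=\{\alpha_1,\dots,\alpha_q\}$. Let $y_j(t)$, $0\le t\le1$, be the constant speed geodesic from $x_i$ to $y_j$, and let $Y_j$ be its initial vector. Its $\alpha_j$--coordinate is zero, since walls are convex.

Do this for all $i$, equivariantly. The length of one period of the piecewise geodesic through the points $y_j(t)$ is a convex function of $t$, equal to $L$ at $t=0$. By the first variation formula, its derivative at $0$ is the sum over $i=1,\dots,k$ of
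\begin{equation}\label{eq:variation}
-\langle Y_1,u_i^-\rangle+\sum_{j=1}^{q-1}|Y_{j+1}-Y_j|-\langle Y_q,u_i^+\rangle .
\end{equation}

In the Euclidean space $\RR^{\sigma_i}\times T_{x_i}\calS(\sigma_i)$, put $e_0=-u_i^-$, and obtain $e_j$ from $e_{j-1}$ by changing the sign of the $\alpha_j$--coordinate. These are unit vectors, and $e_q=u_i^+$ by the reflection law. Since $|Y_{j+1}-Y_j|\ge\langle Y_{j+1}-Y_j,e_j\rangle$, the quantity \eqref{eq:variation} is at least
\[
\sum_{j=1}^q\langle Y_j,e_{j-1}-e_j\rangle=0 .
\]
By convexity the length at $t=1$ is at least $L$.
\end{proof}

\section{Bottlenecks for periodic paths}\label{sec:bottleneck}

The next proposition forces an axis through a prescribed small region of $\T$. It makes no assumption about how close the rest of the path comes to the walls.

\begin{prop}\label{prop:bottleneck}
Given $r,\lambda>0$ there are $\beta_0,C>0$ with the following property. Let $\Phi\in\Mod(S)$, and let $\gamma$ be a $\Phi$--periodic piecewise geodesic in $\T$ whose exterior angles over one period add up to $\beta\le\beta_0$. Let $J$ be a geodesic segment of $\gamma$ of length $r$. Suppose that the closed $r$--neighborhood of $J$ lies in $\T$, and that the sectional curvatures there are at most $-\lambda^2$.

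Then $\Phi$ is pseudo-Anosov, and every point of $J$ is within $C\beta$ of its axis.
\end{prop}

\begin{proof}
Let $A\subset\oT$ be a fixed point or an axis of $\Phi$, and let $h=\dist(\cdot,A)$. This function is convex, $1$--Lipschitz and $\Phi$--invariant. So $h\circ\gamma$ is periodic and is convex on each side of $\gamma$. At a corner its derivative drops by at most the exterior angle. The derivative has mean zero, and therefore
\begin{equation}\label{eq:slope}
|(h\circ\gamma)'|\le\beta
\end{equation}
everywhere, for both one-sided derivatives. We assume $\beta_0\le1/8$.

Let $h_0=\min_Jh$, and suppose for now that $h_0>0$. Put $\eta=\min(h_0,r/8)$ and $K=\{h\le h_0-\eta\}$. This set is closed and convex, and outside it $\dist(\cdot,K)=h-h_0+\eta$. By \eqref{eq:slope},
\[
\eta\le\dist(\cdot,K)\le r/4\qquad\text{on }J .
\]
Let $y_1,y_2$ be the endpoints of $J$, and let $z_1,z_2$ be their nearest points in $K$. The geodesic quadrilateral $y_1y_2z_2z_1$ lies in the $r$--neighborhood of $J$, which is convex. Cut it along a diagonal and fill in each of the two triangles by geodesics from a vertex. This gives a ruled disk $Q$ whose Gaussian curvature is at most $-\lambda^2$.

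\subsubsection*{The total curvature of $Q$ is small}
The angles of the quadrilateral at $z_1$ and $z_2$ are at least $\pi/2$, since these are nearest points in a convex set. By \eqref{eq:slope} and the first variation formula, the angles at $y_1$ and $y_2$ have cosine at most $\beta$, so they are at least $\pi/2-2\beta$. The intrinsic angles of $Q$ are no smaller than these. The Gauss--Bonnet theorem gives
\begin{equation}\label{eq:GB}
\lambda^2\Area(Q)\le4\beta .
\end{equation}
If $z_1=z_2$, the same bound follows from the remaining triangle.

\subsubsection*{The area of $Q$ is large unless $\eta$ is small}
The side $z_1z_2$ lies in $K$, so it is at distance at least $\eta$ from $J$. The sides $y_1z_1$ and $y_2z_2$ have length at most $r/4$, so they are at distance at least $r/2$ from each other. Consider the map $Q\to\RR^2$ whose coordinates are the distances to $J$ and to $y_1z_1$. Its Jacobian is at most $1$, and by a degree argument its image contains $(0,\eta)\times(0,r/2)$. Hence $\Area(Q)\ge\eta r/2$.

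Together with \eqref{eq:GB} this gives $\eta\le8\beta/(\lambda^2r)$. If $\beta_0$ is small this is less than $r/8$, so $\eta=h_0$. Using \eqref{eq:slope} once more, we get $h\le C\beta$ on $J$, with $C=r+8/(\lambda^2r)$. This bound also holds if $h_0=0$.

Finally take $\beta_0$ so small that $C\beta_0<r/2$. Then $A$ is not a point, since $J$ has length $r$. So $A$ is an axis. It meets the $r$--neighborhood of $J$, hence lies in $\T$, and $\Phi$ is pseudo-Anosov.
\end{proof}

\section{Filling a billiard path}\label{sec:fill}

In this section we prove Theorem \ref{thm:fill}. Fix the billiard path $B$. Constants may depend on $B$ but not on $n$, and $N$ is always assumed large. Fix $r>0$ such that the sides of $B$ are longer than $3r$ and each ball of radius $10r$ about a vertex lies in the chart at that vertex.

\subsection{Locating the axis}

\begin{lem}\label{lem:axis}
The class $\Phi_n$ is pseudo-Anosov, and its axis $A_n$ can be parametrized so that
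\[
d\big(A_n(t),B_n(t)\big)=O(N^{-1/6})\qquad\text{for }|t|\le2L .
\]
\end{lem}

\begin{proof}
Work near the $i$th vertex, and let $p^-=c_i^-(r)$ and $p^+=T_ic_i^+(r)$. The geodesic $p^-p^+$ lies in $\T$ and in the ball of radius $r$ about $x_i$, and has length at most $2r$. Along it $\theta_\alpha$ changes by $|n_{i,\alpha}|+O(1)$ in absolute value. By Theorem \ref{thm:chart}, its length is at least a constant times $|n_{i,\alpha}|\min\rho_\alpha^3$. Hence
\begin{equation}\label{eq:depth}
\dist\big(p^-p^+,W(\alpha)\big)=O\big(|n_{i,\alpha}|^{-1/3}\big)\qquad\text{for }\alpha\in\sigma_i .
\end{equation}
Add to the geodesic a detour to each of these walls and back. Lemma \ref{lem:minimal}(1), applied to $B_n$, then gives
\[
d(p^-,p^+)\ge2r-O(N^{-1/3}).
\]
By $\CAT(0)$ comparison, the triangle $p^-x_ip^+$ has angles $O(N^{-1/6})$ at $p^\pm$, and the geodesic $p^-p^+$ fellow-travels the other two sides at distance $O(N^{-1/6})$.

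Let $\gamma$ be obtained from $B_n$ by cutting every corner in this way. It is a $\Phi_n$--periodic piecewise geodesic in $\T$, with total exterior angle $O(N^{-1/6})$ per period. Its corners are translates of finitely many points of $\T$ that do not depend on $n$, and its sides have length at least $r$. So Proposition \ref{prop:bottleneck} applies, with uniform constants, to a short segment at each corner. We conclude that $\Phi_n$ is pseudo-Anosov, and that every corner of $\gamma$ is within $O(N^{-1/6})$ of $A_n$.

The angles of $\gamma$ are close to $\pi$ and its sides have definite length. So the projections of the corners to $A_n$ occur in order, and the distance between consecutive projections is the length of the corresponding side, up to $O(N^{-1/6})$. The lemma follows from convexity of the distance between geodesics.
\end{proof}

By periodicity, this proves the first assertion of Theorem \ref{thm:fill}. We also record which walls come close to the axis.

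\begin{lem}\label{lem:walls}
There is $\eta_0>0$ such that for large $N$ the following hold.
\begin{enumerate}
\item The walls within $\eta_0$ of $A_n$ are exactly the walls $W(G_i\alpha)$, with $i\in\ZZ$ and $\alpha\in\sigma_i$. They are pairwise distinct, and so they form $w$ orbits under $\Phi_n$.
\item For $1\le i\le k$, the distance from $A_n$ to $W(G_i\alpha)$ is $O(|n_{i,\alpha}|^{-1/3})$. It is attained at a time in $(t_i-r,t_i+r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each side of $B$ is compact, so it is at a definite distance from all walls except those through its endpoints. By Lemma \ref{lem:axis}, only the listed walls can come within some fixed $\eta_0$ of $A_n$.

The distance from $A_n(t)$ to $W(G_i\alpha)$ is convex in $t$. It is $O(N^{-1/6})$ at $t_i$, and it is bounded below by a positive constant at $t_i\pm r$. So the same lower bound holds whenever $|t-t_i|\ge r$. This locates the minimum, and shows that walls belonging to different vertices are distinct.

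The points $A_n(t_i\pm r)$ are close to $p^\pm$. So the argument for \eqref{eq:depth} applies to the segment of $A_n$ between them.
\end{proof}

\subsection{Comparing lengths near a vertex}
Put $R=N^{-1/7}$. This scale is chosen so that
\begin{equation}\label{eq:scales}
N^{-1/6}=o(R),\qquad R^{-2}=o(N),\qquad R^4=o(N^{-1/2}).
\end{equation}
Write
\[
\Delta_i=\kappa\sum_{\alpha\in\sigma_i}s_{i,\alpha}|n_{i,\alpha}|^{-1/2}.
\]
For points $y^-,y^+$ in the chart at $x_i$, let $d_0$ be their distance in the product metric. Let $d_*$ be the length, in the product metric, of the shortest path between them that meets every wall of $\sigma_i$. If $d_Z$ and $d_\alpha$ are the distances between their components in $Z$ and $H_\alpha$, then
\begin{equation}\label{eq:product}
d_0^2=d_Z^2+\sum_\alpha d_\alpha^2,\qquad
d_*^2=d_Z^2+\sum_\alpha\big(\rho_\alpha(y^-)+\rho_\alpha(y^+)\big)^2 .
\end{equation}
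By Theorem \ref{thm:chart}, a path of length $O(R)$ within $O(R)$ of $x_i$ has the same length in the WP metric and in the product metric, up to $O(R^4)$. In particular, $d_0=d(y^-,y^+)+O(R^4)$ for points within $O(R)$ of $x_i$.

\begin{lem}\label{lem:deficit}
Let $y^\pm$ be either the two points $B_n(t_i\pm R)$ or the two points $A_n(t_i\pm R)$. Then
\[
d_*-d_0=\Delta_i+o(N^{-1/2}).
\]
\end{lem}

\begin{proof}
We first check that in both cases
\begin{equation}\label{eq:coords}
\rho_\alpha(y^\pm)=(s_{i,\alpha}+o(1))R,\qquad
|\theta_\alpha(y^+)-\theta_\alpha(y^-)|=|n_{i,\alpha}|+O(R^{-2}).
\end{equation}
Along the fixed geodesics $c_i^\pm$ we have $\rho_\alpha=(s_{i,\alpha}+o(1))t$ as $t\to0$. They have unit speed, so $|\dot\theta_\alpha|=O(t^{-3})$, and hence $\theta_\alpha(c_i^\pm(R))=O(R^{-2})$. Applying $T_i$ to $c_i^+$ gives \eqref{eq:coords} for the points on $B_n$.

By Lemma \ref{lem:axis} and \eqref{eq:scales}, the points on $A_n$ are within $o(R)$ of those on $B_n$. Moving a distance $o(R)$ changes $\rho_\alpha$ by $o(R)$, and changes $\theta_\alpha$ by $o(R/R^3)$. So \eqref{eq:coords} holds for these points too. The same comparison shows that $d_0=(2+o(1))R$ in both cases, since $A_n$ is a geodesic.

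We have $R\,|n_{i,\alpha}|^{1/2}\to\infty$ and $R^{-2}=o(|n_{i,\alpha}|)$. So Lemma \ref{lem:model} gives
\[
d_\alpha=\rho_\alpha(y^-)+\rho_\alpha(y^+)-(\kappa+o(1))\,|n_{i,\alpha}|^{-1/2}.
\]
Substituting in \eqref{eq:product}, we find
\[
d_*^2-d_0^2=4R\,\Delta_i\,(1+o(1)).
\]
Since $\Delta_i=O(N^{-1/2})=o(R)$, it follows that $d_*+d_0=(4+o(1))R$. Dividing gives the lemma.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:fill}}
We use Lemma \ref{lem:deficit} once in each direction.

\subsubsection*{The upper bound}
The arc of $B_n$ between $y^\pm=B_n(t_i\pm R)$ has WP length $2R$ and meets every wall of $\sigma_i$. So $d_*\le2R+O(R^4)$. By Lemma \ref{lem:deficit} and \eqref{eq:scales},
\[
d(y^-,y^+)\le2R-\Delta_i+o(N^{-1/2}).
\]
Replace this arc by a geodesic, for $i=1,\dots,k$, and extend periodically. We obtain
\[
\|\Phi_n\|\le L-\sum_i\Delta_i+o(N^{-1/2}).
\]

\subsubsection*{The lower bound}
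For $y^\pm=A_n(t_i\pm R)$ we have $d_0=2R+O(R^4)$. By Lemma \ref{lem:deficit}, these points are joined by a path that meets every wall of $\sigma_i$ and has WP length at most $2R+\Delta_i+o(N^{-1/2})$. Insert these paths into $A_n$, for $i=1,\dots,k$, and extend periodically. Lemma \ref{lem:minimal}(2), applied to $B_n$, gives
\[
L\le\|\Phi_n\|+\sum_i\Delta_i+o(N^{-1/2}).
\]
This completes the proof. \qed

\medskip
Note that $\sum_i\Delta_i$ is at least a positive constant times $N^{-1/2}$. Therefore
\begin{equation}\label{eq:below}
\|\Phi_n\|<L\ \text{ for large }N,\qquad\text{and}\qquad \|\Phi_n\|\to L\ \text{ as }N\to\infty .
\end{equation}

\section{Limits of closed geodesics}\label{sec:limit}

In this section we prove Theorem \ref{thm:limit}. Let $\zeta_m$ be the axis of $\Phi_m$, and assume that $\|\Phi_m\|\to L$. We pass to subsequences without comment.

\subsection{The limit meets Teichm\"uller space}
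Apply Theorem \ref{thm:GLT} on an interval $[0,D]$ with $D>\xi L$. Suppose that $\tau$ contains a curve $\alpha$. All the twists $U_{i,m}$ fix $\alpha$, so the curve $\alpha_m=g_m^{-1}\alpha$ has length tending to zero along all of $\zeta_m([0,D])$. Then the $\xi+1$ curves $\Phi_m^{-j}\alpha_m$, $0\le j\le\xi$, are all short at $\zeta_m(0)$. By the collar lemma they are pairwise disjoint or equal, so two of them coincide. This is impossible for a pseudo-Anosov class. Hence $\tau=\emptyset$.

Shifting the parameters and conjugating, we may therefore assume that $\zeta_m(0)$ converges to a point of $\T$. By proper discontinuity, $L>0$.

\subsection{The limit is a closed polygon}
Apply Theorem \ref{thm:GLT} again, on $[0,L+1]$, and conjugate so that $g_m=1$. The points $\zeta_m(0)$ and $\zeta_m(\|\Phi_m\|)$ stay in a compact part of moduli space, so $\zeta(0)$ and $\zeta(L)$ lie in $\T$. Discard the times $t_i$ with $\sigma_i=\emptyset$, across which $\zeta$ is a geodesic. Let $t_1,\dots,t_k$ be the remaining times in $(0,L)$.

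The classes $U_{k,m}\cdots U_{1,m}\Phi_m$ take $\zeta_m(0)$ to points converging to $\zeta(L)$. By proper discontinuity we may assume that they all equal one class $\psi$. Then $\zeta(L+t)=\psi\zeta(t)$ for small $t\ge0$, and
\[
\Phi_m=U_{1,m}^{-1}\cdots U_{k,m}^{-1}\,\psi .
\]
We have $k\ge1$, because the $\Phi_m$ are pairwise non-conjugate. So $\zeta|_{[0,L]}$ extends to a closed polygon $B$ with monodromy $\psi$. The $\Phi_m$ are its fillings, with $T_i=U_{i,m}^{-1}$. We may assume that each exponent either is constant or tends to infinity in absolute value.

\subsection{The reflection law}
Fix $i$. Let $\sigma'\subseteq\sigma_i$ consist of the curves whose exponents tend to infinity, and let $T'$ be the product of the constant twists about the others. Let $\bar u$ be obtained from $u_i^+$ by changing the signs of the coordinates in $\sigma'$. We claim that $\bar u=-u_i^-$.

Suppose not. Then $|u_i^--\bar u|<2$. Fold the straight segment from $u_i^-$ to $\bar u$ back into the tangent cone at $x_i$. This gives a polygonal path from $u_i^-$ to $u_i^+$, of length less than $2$, with a vertex in the $\alpha$--coordinate hyperplane for each $\alpha\in\sigma'$. By Theorem \ref{thm:cone} these vertices are initial vectors of geodesics in the corresponding walls, and $T'c_i^+$ has initial vector $u_i^+$. So for some small $t>0$ there is a path from $c_i^-(t)$ to $T'c_i^+(t)$ that meets every wall of $\sigma'$ and has length $2t-\ep$, with $\ep>0$ independent of $m$.

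At the point where this path meets $W(\alpha)$, apply the required power of $T_\alpha$ to the rest of the path. Doing this for each $\alpha\in\sigma'$ gives a path of the same length from $c_i^-(t)$ to $T_ic_i^+(t)$. Inserting it into the twisted polygon shows that $\|\Phi_m\|\le L-\ep$ for all $m$. This is a contradiction, and proves the claim.

All the $\alpha$--coordinates of $u_i^-$ and $u_i^+$ are positive. So the equation $\bar u=-u_i^-$ forces $\sigma'=\sigma_i$, and it is then exactly the reflection law. Thus $B$ is a closed billiard path and $N\to\infty$. \qed

\section{The structure of the spectrum}\label{sec:spectrum}

\subsection{Well-ordering}
By Theorem \ref{thm:limit} and \eqref{eq:below}, any sequence of pairwise non-conjugate pseudo-Anosov classes of bounded length has a subsequence whose lengths converge to their limit strictly from below. So $\Spec(S)$ contains no infinite decreasing sequence, and no length is attained by infinitely many classes. This is part (1) of Theorem \ref{thm:spectrum}. The closure of a well-ordered set of real numbers is well ordered as well.

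\subsection{Derived sets}
Part (2) follows from the next proposition. Indeed, it shows that $\Lambda_0$ is closed, and $\Spec(S)$ is dense in $\Lambda_0$ by \eqref{eq:below}.

\begin{prop}\label{prop:derived}
For each $j\ge0$, the set of accumulation points of $\Lambda_j$ is $\Lambda_{j+1}$.
\end{prop}

\begin{proof}
Suppose that $L_m\in\Lambda_j$ converge to $L$, with $\ep_m=|L-L_m|>0$. By \eqref{eq:below} and Lemma \ref{lem:walls}, there are pseudo-Anosov classes $\Phi_m$ such that
\begin{itemize}
\item $\big|\,\|\Phi_m\|-L_m\big|\le\ep_m/4$, and
\item at least $j$ orbits of walls come within $\ep_m/(8j+8)$ of the axis of $\Phi_m$.
\end{itemize}
If $L_m$ is the length of a path of weight zero, we take that closed geodesic itself.

The lengths $\|\Phi_m\|$ tend to $L$ and differ from it. So we may assume that the $\Phi_m$ are pairwise non-conjugate. By Theorem \ref{thm:limit} we may assume that they are fillings, with $N\to\infty$, of a billiard path $B$ of length $L$ and weight $w\ge1$. By Lemma \ref{lem:walls}(1), $w\ge j$.

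Suppose that $w=j$. Then for large $m$ the $j$ orbits of walls above are exactly those through the vertices of the twisted billiard path. Add to the axis a detour to each of them, at the nearest point. This adds less than $\ep_m/4$ to the length of a period, and by Lemma \ref{lem:walls}(2) the walls are met in the correct order. Lemma \ref{lem:minimal}(2) and \eqref{eq:below} give
\[
0<L-\|\Phi_m\|<\ep_m/4 .
\]
Hence $|L-L_m|<\ep_m/2$, a contradiction. So $w\ge j+1$ and $L\in\Lambda_{j+1}$.

Conversely, let $B$ have length $L$ and weight $w\ge j+1$. If $w=1$ then $j=0$, and \eqref{eq:below} shows that $L$ is an accumulation point of $\Lambda_0$. Suppose that $w\ge2$. Set one exponent equal to a large number $m$, and let the other $w-1$ exponents tend to infinity. By Lemma \ref{lem:walls}, the distances from the axis to $w-1$ orbits of walls tend to zero. In particular infinitely many conjugacy classes occur.

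By Theorem \ref{thm:limit}, a subsequence consists of conjugates of fillings of a billiard path $B'$, with $N\to\infty$. Lemma \ref{lem:walls}(1), applied to $B'$, shows that its weight is at least $w-1\ge j$. So its length $L(m)$ belongs to $\Lambda_j$. Theorem \ref{thm:fill}, applied to $B$, gives
\[
L-L(m)=(\kappa s+o(1))\,m^{-1/2}\qquad\text{as }m\to\infty,
\]
where $s>0$ is the sine associated to the chosen exponent. So $L$ is an accumulation point of $\Lambda_j$.
\end{proof}

\subsection{The order type}
We first bound the weight of a billiard path $B$ in terms of its length. Take a filling with $N$ large. By Lemma \ref{lem:walls}(1), no curve is pinched at two different vertices of $B_n$. The curves pinched along an arc of $B_n$ of length less than $\delta$ are pairwise disjoint, by \S\ref{subsec:WP}, so there are at most $\xi$ of them. Averaging over such arcs gives $w\le\xi L/\delta$. Hence
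\[
c:=\sup_B\ \frac{w}{L}\le\frac{\xi}{\delta}.
\]

Next we show that $c>0$. Let $\alpha$ and $\alpha'$ be curves that fill $S$. By Thurston's construction \cite{Th88}, the classes $T_\alpha^mT_{\alpha'}^{-m}$ are pseudo-Anosov, and their dilatations tend to infinity. They move a point of $W(\alpha)$ by at most twice its distance to $W(\alpha')$. So Theorem \ref{thm:limit} produces a billiard path of positive weight.

Traversing a billiard path several times multiplies its weight and its length by the same integer. Therefore $w(L)/L\to c$.

Accumulation in $\Lambda_0$ is only from below. By induction on $j$, the part of $\Spec(S)$ in any left neighborhood of a point of $\Lambda_j$, $j\ge1$, has order type at least $\omega^j$. Conversely, if $\Spec(S)\cap[0,L]$ has order type at least $\omega^j$, then the supremum of its first $\omega^j$ elements lies in the $j$th derived set $\Lambda_j$ and is at most $L$. This gives the bounds in part (3), and completes the proof of Theorem \ref{thm:spectrum}. \qed

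\medskip
On the once-punctured torus each wall is a single point, so every closed polygon is a billiard path with $s=1$. The geodesic between the walls of the slopes $\infty$ and $0$ is one period of such a path, of weight $1$ and length $\delta$, with monodromy $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. It attains the bound $w\le L/\delta$. This justifies the example in the introduction.

\subsection{Counting below the first accumulation point}
We now prove Theorem \ref{thm:count}. Every billiard path of length $L_1$ and positive weight has weight $1$. Otherwise $L_1$ would lie in $\Lambda_2$, and would be a limit from below of points of $\Lambda_1$. The fillings of such a path form a \emph{family} $\{T_\alpha^n\psi\}_{n\in\ZZ}$.

We claim that finitely many families contain, up to conjugacy, all but finitely many of the classes with $\|\Phi\|<L_1$. Enumerate the countably many families. If the claim failed, we could choose pairwise non-conjugate classes $\Phi_m$ with $\|\Phi_m\|<L_1$, such that $\Phi_m$ is not conjugate into any of the first $m$ families. Their lengths can accumulate only at $L_1$. So Theorem \ref{thm:limit} puts a subsequence into a single family, which is a contradiction. Fix a finite collection of families as in the claim, of minimal size.

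Suppose that $g$ conjugates $T_\alpha^n\psi$ to $T_{\alpha'}^{n'}\psi'$, where both families are in the collection and $|n|,|n'|$ are large. Then $g$ takes one axis to the other. By Lemma \ref{lem:walls}, after composing $g$ with a power of $T_\alpha^n\psi$ we may assume that $g\alpha=\alpha'$. It follows that
\[
g\,T_\alpha^m\psi\,g^{-1}=T_{\alpha'}^{\,m+n'-n}\psi'\qquad\text{for all }m\in\ZZ .
\]
By minimality the two families are the same. If $n\ne n'$, then infinitely many members of this family are conjugate to one another, contrary to \eqref{eq:below}. So the members of our families with large exponents are pairwise non-conjugate.

Let $s_1,\dots,s_q$ be the sines associated to these families. By Theorem \ref{thm:fill}, the $j$th family has $(2+o(1))(\kappa s_j/\ep)^2$ members of length at most $L_1-\ep$. Therefore
\[
P(L_1-\ep)\sim\frac{2\kappa^2\,(s_1^2+\dots+s_q^2)}{\ep^2}\qquad\text{as }\ep\to0^+ .
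\]
This proves Theorem \ref{thm:count}. \qed

\begin{thebibliography}{LMST}

\bibitem[BrB]{BrB} M. Bridgeman and K. Bromberg, \emph{Strata separation for the Weil--Petersson completion and gradient estimates for length functions}, J. Topol. Anal.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Br]{Br} J. Brock, \emph{Weil--Petersson translation distance and volumes of mapping tori}, Comm. Anal. Geom. \textbf{11} (2003).

\bibitem[BB]{BB} J. Brock and K. Bromberg, \emph{Inflexibility, Weil--Petersson distance, and volumes of fibered $3$--manifolds}, Math. Res. Lett. \textbf{23} (2016), 649--674.

\bibitem[BMM]{BMM} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil--Petersson geodesics I: ending laminations, recurrence, and flows}, Geom. Funct. Anal. \textbf{19} (2010).

\bibitem[DW]{DW} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil--Petersson isometries}, Amer. J. Math. \textbf{125} (2003).

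\bibitem[LMST]{LMST} C. Leininger, Y. Minsky, J. Souto and S. Taylor, \emph{Weil--Petersson translation length and manifolds with many fibered fillings}, Adv. Math. \textbf{376} (2021).

\bibitem[Mas]{Mas} H. Masur, \emph{Extension of the Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976).

\bibitem[MM]{MM} Y. Minsky and B. Modami, \emph{Bottlenecks for Weil--Petersson geodesics}, arXiv:2001.11476.

\bibitem[Mod15]{Mod15} B. Modami, \emph{Prescribing the behavior of Weil--Petersson geodesics in the moduli space of Riemann surfaces}, J. Topol. Anal. \textbf{7} (2015).

\bibitem[Mod16]{Mod16} B. Modami, \emph{Asymptotics of a class of Weil--Petersson geodesics and divergence of Weil--Petersson geodesics}, Algebr. Geom. Topol. \textbf{16} (2016).

\bibitem[NZ]{NZ} W. Neumann and D. Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology \textbf{24} (1985).

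\bibitem[Th79]{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[Th88]{Th88} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. \textbf{19} (1988).

\bibitem[W03]{W03} S. Wolpert, \emph{Geometry of the Weil--Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry VIII, International Press, 2003.

\bibitem[W08]{W08} S. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. \textbf{79} (2008).

\bibitem[Y04]{Y04} S. Yamada, \emph{On the geometry of Weil--Petersson completion of Teichm\"uller spaces}, Math. Res. Lett. \textbf{11} (2004).

\bibitem[Y10]{Y10} S. Yamada, \emph{Weil--Petersson geometry of Teichm\"uller--Coxeter complex and its finite rank property}, Geom. Dedicata \textbf{145} (2010).

\end{thebibliography}

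\end{document}
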